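\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\irr}{irr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\title{Root numbers and the square-free sieve up to degree nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a one-parameter family of elliptic curves over $\Q$ with a place of multiplicative reduction. Helfgott showed that its root numbers average to zero if two conjectures on binary forms hold. One is Chowla's. The other says that large square factors are rare among the values of a form. It has been known since 1992 when the irreducible factors of the form have degree at most $6$.

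We prove the second conjecture up to degree $9$, with a power saving, and enlarge accordingly the class of families whose average root number is known to vanish. The same method gives the expected density of $k$-free values in degree $d$ for $k>(1/4+o(1))d$ in one variable, and for $k>(1/8+o(1))d$ for binary forms. The previous constants were $3/4$ and $7/18$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Root numbers in families}
Let $\cE$ be an elliptic curve over $\Q(t)$. Each non-singular fiber $\cE(t)$, $t\in\Q$, has a root number $W(\cE(t))=\pm1$, the sign in the functional equation of its $L$-function. We ask whether the two signs are equally frequent.

We use the language of \cite{He1}. A place of $\Q(t)$ corresponds to an irreducible binary form. Let $M_\cE$ be the product of these forms over the places of multiplicative reduction. Let $B'_\cE$ be their product over the places at which every quadratic twist of $\cE$ has bad reduction. We say that $W(\cE(t))$ \emph{averages to zero over the rationals} if, for every sector $S$ and lattice coset $L$, the sum of $W(\cE(y/x))$ over the coprime pairs in $S\cap L\cap[-N,N]^2$ is $o(N^2)$.

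Chowla's conjecture $\mathfrak B_2(P)$ for a binary form $P$ asserts that the sum of $\lambda(P(x,y))$ over $S\cap L\cap[-N,N]^2$ is $o(N^2)$ for all $S$ and $L$. Here $\lambda$ is the Liouville function.

\subsection{The square-free sieve}
For a form $P\in\Z[x,y]$ without repeated factors and for $k\ge2$, put
\[
T_k(N)=\#\{|x|,|y|\le N:\ \gcd(x,y)=1,\ p^k\mid P(x,y)\text{ for some prime }p>N\}.
\]
Conjecture $\mathfrak A_2(P)$ asserts that $T_2(N)=o(N^2)$. It enters our problem through the following result of Helfgott (\cite[\S1.7]{He1}; see also \cite[\S2.3]{He2}).

\medskip
\noindent\textbf{(H)} \emph{Suppose that $M_\cE$ is not constant and that $\mathfrak A_2(B'_\cE)$ holds. Then $W(\cE(t))$ averages to zero over the rationals if and only if $\mathfrak B_2(M_\cE)$ holds.}

\subsection{Previous results}
Write $\deg_{\irr}P$ for the largest degree of an irreducible factor of $P$. Greaves \cite{Gr} proved $\mathfrak A_2(P)$ for $\deg_{\irr}P\le6$. The bounds for $T_2(N)$ given in \cite{He1} are $O(N^{1.954})$ in degree $5$ and $O(N^2(\log N)^{-1/2})$ in degree $6$. Granville \cite{Gra} derived the general case from the $abc$ conjecture. In one variable, Hooley \cite{Ho} settled cubics, and a recent preprint of OpenAI \cite{OA} settles quartics.

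Now let $d=\deg_{\irr}P$ be arbitrary. In one variable, the expected density of $k$-free values is known for $k\ge(3d+1)/4$ by Browning \cite{Br}, and for $k\ge d-2$ by \cite{OA}. Heath-Brown \cite{HB2} reached $k\ge(5d+3)/9$ for the binomials $x^d+c$. For binary forms it is known for $k\ge(d-2)/2$ by \cite{Gr}, and for $k>7d/18$ by Xiao \cite{Xi}.

Conjecture $\mathfrak B_2(P)$ is known for square-free $P$ of degree $1$, $2$ or $3$ \cite{He1}. It is also known for any product of pairwise non-proportional linear forms, by \cite[Prop.~9.1]{GT1} together with \cite{GT2} and \cite{GTZ}.

\subsection{Results}

\begin{thm}\label{thm:sq}
Let $F\in\Z[x,y]$ be an irreducible form of degree $d$, where $5\le d\le9$. Then $T_2(N)\ll_F N^{c_d}$, with
\[
c_5=1.46,\quad c_6=1.68,\quad c_7=1.79,\quad c_8=1.97,\quad c_9=1.998 .
\]
Moreover, $\mathfrak A_2(P)$ holds for every square-free form $P$ with $\deg_{\irr}P\le9$, and
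\[
\#\{|x|,|y|\le N: P(x,y)\text{ square-free}\}
=4N^2\prod_p\Bigl(1-\frac{\ell_2(p^2)}{p^4}\Bigr)+o(N^2),
\]
where $\ell_2(m)$ is the number of zeros of $P$ in $(\Z/m)^2$.
\end{thm}

\begin{thm}\label{thm:root}
Let $\cE$ be an elliptic curve over $\Q(t)$ with $M_\cE$ non-constant and $\deg_{\irr}B'_\cE\le9$. Then $W(\cE(t))$ averages to zero over the rationals if and only if $\mathfrak B_2(M_\cE)$ holds. In particular, it does so unconditionally if $\deg M_\cE\le3$, or if $M_\cE$ splits into linear factors over $\Q$.
\end{thm}

Let $C_w=\frac1{w+1}\binom{2w}{w}$ be the $w$th Catalan number, and set
\[
\Theta_d=\sum_{w=1}^{d-1}\Bigl(1+\frac1w\Bigr)C_w^{-1/w}=\frac d4+O(\log^2d).
\]

\begin{thm}\label{thm:k}
Let $d,k\ge2$. For an irreducible form $F$ of degree $d$,
\[
T_k(N)\ll_{F,k,\epsilon}N^{\Theta_d/k+\epsilon}.
\]
Let $P$ be an integer polynomial without repeated factors and with $\deg_{\irr}P\le d$. Suppose either that $P$ is in one variable and $k>\Theta_d$, or that $P$ is a binary form and $k>\Theta_d/2$. Then the arguments at which $P$ is $k$-free have a density, equal to the product of the local densities.
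\end{thm}

For instance, $\Theta_{10}<7$ and $\Theta_{12}<8$. The range of $k$ is new for every $d\ge10$ in one variable, and for every $d\ge11$ for forms. We do not prove $\mathfrak A_2$ in all degrees; see \S\ref{sec:final}.

\subsection{Guide to the text}
In \S\ref{sec:pre} we turn a large factor $p^k$ into an equation $\alpha\beta^k=x-\theta y$ in a number field. In \S\ref{sec:det} we count its solutions by cutting them down, one dimension at a time, with the $p$-adic determinant method. The cost of a cut depends on the degree of the variety being cut, and \S\ref{sec:deg} bounds these degrees from below. The theorems follow in \S\ref{sec:proofs}.

Much of the framework is borrowed. The determinant method is due to Bombieri and Pila \cite{BP} and, in its $p$-adic form, to Heath-Brown \cite{HB1}. Heath-Brown \cite{HB2} and Reuss \cite{Re} combined it with factorization in a number field. The use of composite moduli, and the comparison of auxiliary varieties for neighbouring moduli, come from Salberger \cite{Sa}. The closest work is \cite{OA}. Its affine counting theorem is the model for our Proposition~\ref{prop:count}, and it also uses ramification to treat curves and surfaces of low degree.

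There are three further ingredients. First, we impose congruences on $\beta$ alone and leave $x/y$ free, which saves a dimension. Second, the primes $p$ being counted force our varieties to meet each coordinate hyperplane away from the others, and this raises their degrees. Third, the remaining varieties project to hypersurfaces in a variety with factorial coordinate ring, where degrees can be read from a single equation.

\section{Notation and preliminaries}\label{sec:pre}

\subsection{From primes to points}
Fix an irreducible form $F$ of degree $d\ge2$, an integer $k\ge2$ and a real number $c\ge1$. Throughout, $N$ is large, and no implied constant depends on $N$. Let $f_0$ be the coefficient of $x^d$ in $F$. Let $\theta$ be $f_0$ times a root of $F(X,1)$, and let $K=\Q(\theta)$. Then $\theta\in\mathfrak O_K$, and $f_0x-\theta y$ has norm $f_0^{d-1}F(x,y)$. We write $\gamma_1,\dots,\gamma_d$ for the conjugates of $\gamma\in K$.

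A prime $p>N$ accounts for $O(1)$ of the pairs counted by $T_k(N)$. Indeed, $p\nmid y$, and $x/y$ is one of at most $d$ roots of $F(X,1)$ modulo $p^2$. Two pairs in the same quadrant with the same root satisfy $p^2\mid xy'-x'y$ and $|xy'-x'y|\le N^2$, and so coincide. Thus it suffices to count primes.

For each prime $p>N^c$ that occurs, choose one pair $(x,y)$. Exactly one prime ideal $\mathfrak p$ above $p$ divides $f_0x-\theta y$. It has norm $p$, and its $k$th power divides $f_0x-\theta y$. Choose $\mathfrak c$ from a fixed set of integral representatives of the ideal classes so that $\mathfrak p\mathfrak c=(\beta)$. By the unit theorem we may assume $|\beta_i|\asymp p^{1/d}$ for all $i$. Let $\mu$ be a fixed positive integer divisible by every $\mathfrak c^k$. Then
\begin{equation}\label{eq:fact}
\alpha\beta^k=\mu y\,(t-\theta),\qquad t=f_0x/y,
\end{equation}
for some $\alpha\in\mathfrak O_K$ with $|\alpha_i|\ll Np^{-k/d}$. Hence, for each integer $u\ge1$,
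\begin{equation}\label{eq:size}
\max_i|\alpha_i|^u\,\max_i|\beta_i|^k\ll N^{h_u},\qquad
h_u=1+(u-1)a,\quad a=1-\frac{kc}d .
\end{equation}

Let $b_0,\dots,b_{d-1}$ be the coordinates of $\beta$ in an integral basis. After splitting the primes into $d$ sets and renumbering, we may assume that $b_0\neq0$. Put $z=(b_1/b_0,\dots,b_{d-1}/b_0)$, and let $\cS\subset\Q^d$ be the set of the points $(z,t)$ so obtained. Their coordinates have height $N^{O(1)}$. Distinct primes give distinct $z$, since the norms of two proportional $\beta$'s differ by a $d$th power. Our task is to bound $\#\cS$.

\subsection{Degrees}\label{ss:deg}
Varieties are irreducible over $\C$. The conjugates $\beta_1,\dots,\beta_d$ are independent linear forms in $b_0,\dots,b_{d-1}$, and we use them as coordinates on $\PP^{d-1}$. We do the same for $\alpha$. Thus the Galois group of $\Q$ permutes the coordinates transitively.

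Let $Z\subset\Aff^d$ be a variety on which no $\beta_i$ and no $t-\theta_i$ vanishes identically. Let $Y\subset\PP^{d-1}$ be the closure of its image under $\beta$, and put
\[
w=w(Z)=\dim Y .
\]
If $\dim Z=w$, we call $Z$ a \emph{cover}. Otherwise $\dim Z=w+1$ and $t$ is a free variable on $Z$; we then call $Z$ a \emph{cylinder}.

Setting $\alpha_i=(t-\theta_i)\beta_i^{-k}$ gives a map $(\alpha,\beta)$ from $Z$ to $\PP^{d-1}\times\PP^{d-1}$, birational onto its image. Take a smooth projective model of $Z$ on which this map is a morphism. Let $A$ and $B$ be the pull-backs of the hyperplane class under $\alpha$ and $\beta$. For $w\ge1$, define
\[
D_u(Z)=\begin{cases}(uA+kB)^w&\text{if $Z$ is a cover,}\\[3pt]
\dfrac{(uA+kB)^{w+1}}{(w+1)u}&\text{if $Z$ is a cylinder.}\end{cases}
\]
For a cover we also write $\delta_j=A^jB^{w-j}$, so that $D_1=\sum_j\binom wjk^{w-j}\delta_j$.

We pass to higher models whenever more maps need to be morphisms. The class attached to a map $(\phi_0:\dots:\phi_s)$ is nef, and it is represented by $-\sum_E\min_i\ord_E(\phi_i)\,E$. Omitting some of the $\phi_i$ therefore subtracts an effective divisor. We shall often use \emph{monotonicity}: an intersection number of nef classes does not increase when a factor is replaced by a nef class that is smaller by an effective divisor. For this and for Bertini's theorem, see \cite{La}.

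A \emph{basis} is a set $I$ of $w+1$ indices such that $\beta_I=(\beta_i)_{i\in I}$ maps $Y$ dominantly to $\PP^w$.

\section{A determinant method with one free variable}\label{sec:det}

\subsection{Spanned varieties}
Let $\Psi(e)\ge e$ be a function independent of $N$, to be fixed in Lemma~\ref{lem:anch}.

\begin{defn}
A variety $Z\subset\Aff^d$ of degree $e$ is \emph{spanned} if every polynomial of degree at most $\Psi(e)$ that vanishes on $\cS\cap Z$ vanishes on $Z$.
\end{defn}

Let $Z$ be spanned. Fix a subset of the variables and a degree $e'\le e$. The polynomials in these variables of degree at most $e'$ that vanish on $Z$ form the kernel of a rational matrix with $O_e(1)$ columns and entries of height $N^{O_e(1)}$. By Cramer's rule, they have a basis with integer coefficients of size $N^{O_e(1)}$. This bound does not depend on $\Psi$. A projective variety of degree at most $e$ is cut out by the forms of degree $e$ that vanish on it, so $Z$ and $Y$ are defined over $\Q$.

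If $\dim Z\ge1$, then $\#(\cS\cap Z)>\Psi(e)$, as otherwise a product of linear polynomials would contradict the definition. In particular, a spanned variety with $w=0$ is a point.

\begin{defn}
A variety $Z$ as in \S\ref{ss:deg} is \emph{anchored} if it is defined over $\Q$, if $w\ge1$, and if for each $i$ there is a point of $Y$ at which $\beta_i$ is the only coordinate that vanishes.
\end{defn}

\begin{lem}\label{lem:anch}
If $\Psi$ is large enough, every spanned variety with $w\ge1$ is anchored.
\end{lem}
\begin{proof}
The forms $\cN=\prod_i\beta_i$ and $\cN'=\sum_i\prod_{j\ne i}\beta_j$ lie in $\Z[b_0,\dots,b_{d-1}]$. By Galois conjugation, it is enough to find an algebraic point of $Y$ with $\cN=0$ and $\cN'\ne0$.

Suppose there is none. Let $G_1,\dots,G_s$ be forms as above that cut out $Y$. By the effective Nullstellensatz \cite{Ko}, $(\cN')^\nu$ lies in the ideal $(\cN,G_1,\dots,G_s)$ for some $\nu=O_e(1)$. Solving for the coefficients by Cramer's rule, we get
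\[
g\,(\cN')^\nu=H\cN+\sum_lH_lG_l,
\]
where $H$ and the $H_l$ are integral forms and $g$ is an integer with $0<|g|\le N^{O_e(1)}$.

Take a point of $\cS\cap Z$, with prime $p$. The ring $\mathfrak O_K/p$ is a product of fields. The element $\beta$ vanishes in exactly one of them, and that one is $\mathbb F_p$. So $0$ is a simple root of the characteristic polynomial of $\beta$ modulo $p$. This means that $p\mid\cN(\beta)$ and $p\nmid\cN'(\beta)$, whence $p\mid g$. As the primes are distinct and exceed $N$, we obtain $\#(\cS\cap Z)=O_e(1)$. Take $\Psi(e)$ larger than this bound.
\end{proof}

\subsection{One cut}
Fix an integer $u_0\ge1$ and real numbers $\sigma_1\ge\dots\ge\sigma_{d-1}>0$. For the rest of this section we assume that every anchored $Z$ satisfies
\begin{equation}\label{eq:hyp}
\Bigl(1+\frac1w\Bigr)h_u\,D_u(Z)^{-1/w}\le\sigma_w
\qquad\text{for $u=1$ or for $u=u_0$.}
\end{equation}
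We may assume $a\ge0$, since otherwise $\cS$ is empty. Fix a small $\eta>0$. The letter $q$ will denote a prime in $(N^\eta,2N^\eta]$.

Call $q$ \emph{admissible} for $P\in\cS$ if $q\nmid b_0y$. Let $J$ be a set of primes $q$, and let $\kappa=(\kappa_q)\in\prod_{q\in J}\mathbb F_q^{d-1}$. The \emph{cell} $\cS(J,\kappa)$ consists of the points for which each $q\in J$ is admissible and $z\equiv\kappa_q\pmod q$. No condition is put on $t$.

Let $Z$ be spanned, of degree $e$, with $w\ge1$. Choose $w$ of the coordinates $z_l$ that are algebraically independent on $Z$, and call them $\tilde z$. Let $\zeta$ run over the other $z_l$, and also over $t$ if $Z$ is a cover. Each $\zeta$ satisfies an irreducible equation $G_\zeta(\tilde z,\zeta)=0$ on $Z$, of degree at most $e$, with integer coefficients of size $N^{O_e(1)}$. The polynomial
\[
\Delta_Z=\prod_\zeta\frac{\partial G_\zeta}{\partial\zeta}
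\]
does not vanish identically on $Z$. Call $q$ \emph{good} for $(Z,P)$ if it is admissible for $P$ and $\Delta_Z(P)$ is a $q$-adic unit. If $\Delta_Z(P)\ne0$, all but $O_{e,\eta}(1)$ of the primes $q$ are good.

\begin{lem}\label{lem:cut}
Let $Z$ be as above, and suppose that $\eta\,\#J\ge\sigma_w+\eta$. For each $\kappa$ there is a polynomial $\Phi_{Z,J,\kappa}$ of degree $O_{e,\eta,\#J}(1)$, not identically zero on $Z$, that vanishes at every $P\in Z\cap\cS(J,\kappa)$ for which all $q\in J$ are good.
\end{lem}
\begin{proof}
If $Z$ is a cover, then at such a point $t$ is a simple root of $G_t(\tilde z,\cdot)$ modulo $q$. We split the points into at most $e^{\#J}$ classes according to these roots, treat each class separately, and multiply the resulting polynomials. If $Z$ is a cylinder, we do not split.

Take $u$ as in \eqref{eq:hyp}. Put $j=\dim Z$ and $V=(uA+kB)^j$; note that $V=O_e(1)$. The forms of bidegree $(u,k)$ in $(\alpha,\beta)$ map $Z$ birationally to a variety of degree $V$, which projects onto a hypersurface of degree $V$ in $\PP^{j+1}$. Hence, as $R\to\infty$, we can find
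\[
M=(V/j!+o(1))R^j
\]
monomials of bidegree $(uR,kR)$ in the integral coordinates of $\alpha$ and $\beta$ that are linearly independent on $Z$. Evaluate them at any $M$ of our points. By \eqref{eq:size}, the determinant is an integer of size $O_R(N^{h_uRM})$.

Fix $q\in J$ and one of the points, $P_0$. By \eqref{eq:fact}, each monomial equals
\[
(\mu y)^{uR}\,b_0^{k(1-u)R}\,\phi(z,t),\qquad \phi\in\Z[z,1/\cN(1,z)][t],\quad\deg_t\phi\le uR .
\]
The factor in front is a $q$-adic unit, and so is $\cN(1,z)$. By Hensel's lemma, each $\zeta$ is given at all our points by a single power series over $\Z_q$ in $X=\tilde z-\tilde z(P_0)\in(q\Z_q)^w$.

For a cover, each $\phi$ is therefore a series in the monomials $X^{\mathbf i}$. For a cylinder, it is a series in the terms $t^lX^{\mathbf i}$ with $0\le l\le uR$. In either case, the number of terms with $|\mathbf i|\le\rho R$ is
\[
\bigl(\rho^w/D_u(Z)+o(1)\bigr)M
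\]
for fixed $\rho>0$. When the determinant is expanded multilinearly, only choices of $M$ distinct terms contribute. Its $q$-adic valuation is thus at least the sum of the $M$ smallest values of $|\mathbf i|$. This sum is
\[
\Bigl(\frac w{w+1}D_u(Z)^{1/w}+o(1)\Bigr)RM\ \ge\ \Bigl(\frac{h_u}{\sigma_w}+o(1)\Bigr)RM .
\]

Now $\prod_{q\in J}q\ge N^{\sigma_w+\eta}$. If $R$ is large in terms of $e$ and $\eta$, and then $N$ is large, the determinant must vanish. So a non-trivial linear combination of the $\phi$ vanishes at all our points. Multiply it by a power of $\cN(1,z)$.
\end{proof}

\subsection{Choosing the primes}
A variety produced by Lemma~\ref{lem:cut} may be singular modulo the very primes that produced it. We avoid this by finding many sets of primes that lead to the same variety.

\begin{prop}\label{prop:count}
Under \eqref{eq:hyp}, we have $\#\cS\ll_\epsilon N^{\sigma_1+\dots+\sigma_{d-1}+\epsilon}$.
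\end{prop}
\begin{proof}
Put $\ell=\lceil\sigma_1/\eta\rceil+d+2$. Let $\cP$ be a set of $r$ primes $q$, where the constant $r$ will be chosen last. Fix the polynomials $\Delta_Z$ and $\Phi_{Z,J,\kappa}$ once and for all. For each $Z$ that is not spanned, fix a polynomial $\Phi_Z$ of degree at most $\Psi(\deg Z)$ that vanishes on $\cS\cap Z$ but not on $Z$.

For $J\subset\cP$ with $\#J\le\ell$, and for each $\kappa$, let $\mathfrak V(J,\kappa)$ be the smallest collection of varieties that contains $\Aff^d$ and contains the components of
\begin{enumerate}
\item $Z\cap Z'$, for all members $Z$ and $Z'$;
\item $Z\cap\{\Phi_Z=0\}$, for each member $Z$ that is not spanned;
\item $Z\cap\{\Delta_Z=0\}$, for each spanned member with $w\ge1$;
\item $Z\cap\{\Phi_{Z,J',\kappa|J'}=0\}$, for each spanned member with $w\ge1$ and each $J'\subset J$ with $\eta\,\#J'\ge\sigma_w+\eta$.
\end{enumerate}
Each member other than $\Aff^d$ arises from members of smaller codimension. By induction on the codimension and B\'ezout's theorem, the number of members and their degrees are bounded independently of $N$ and $r$.

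For $P\in\cS(J,\kappa)$, rule (1) shows that there is a smallest member $Z_P(J)$ containing $P$. It is spanned, by (2). If it is not a point, then $\Delta_{Z_P(J)}(P)\ne0$, by (3). Also $Z_P(J)\subset Z_P(J')$ for $J'\subset J$. There is a constant $r_0$, independent of $r$, that bounds both the number of primes inadmissible for $P$ and the number of primes not good for any one such pair $(Z_P(J),P)$.

Fix $P$. If $r$ is large enough, Ramsey's theorem gives a set $\cP'\subset\cP$ of $\ell+r_0$ admissible primes such that, for $J\subset\cP'$ with $\#J\le\ell$, the dimension of $Z_P(J)$ depends only on $\#J$. Call $s\in\{0,\dots,\ell-1\}$ \emph{stable} if the dimensions for the sizes $s$ and $s+1$ agree. At most $d$ values of $s$ are not stable.

Let $s$ be stable. The subsets of $\cP'$ of sizes $s$ and $s+1$ form a connected graph under inclusion. Hence $Z_P(J)$ is one and the same variety $Z$ for all of them. If $w(Z)\ge1$, we can choose $J\subset\cP'$ of size $s$ consisting of primes good for $(Z,P)$. Rule (4) and the minimality of $Z_P(J)$ then force
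\[
s\eta<\sigma_{w(Z)}+\eta .
\]

Take distinct $q_1,\dots,q_\ell\in\cP'$, and put $w_s=w(Z_P(\{q_1,\dots,q_s\}))$. Since the $\sigma_w$ are non-increasing, $w_s\le\#\{w:s\eta<\sigma_w+\eta\}$ for each stable $s$. By the choice of $\ell$, it follows that
\begin{equation}\label{eq:profile}
w_\ell=0,\qquad \eta\sum_{s<\ell}w_s\le\sum_w\sigma_w+(d^2+2d)\eta .
\end{equation}

There are $O(1)$ possible sequences $(q_s)$ and $(w_s)$, so we may count the points $P$ that share them. Suppose that $z$ is known modulo $q_1,\dots,q_s$. Then $P$ lies on one of $O(1)$ spanned varieties of bounded degree with $w=w_s$. On such a variety, any $w_s+1$ of the $z_l$ satisfy a primitive integral equation of bounded degree. These equations remain non-trivial modulo $q_{s+1}$, where they define an algebraic set of bounded degree and of dimension at most $w_s$. This leaves $O(q_{s+1}^{w_s})$ choices for $z$ modulo $q_{s+1}$. After $\ell$ steps, $P$ is one of $O(1)$ points. Now use \eqref{eq:profile} and take $\eta$ small.
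\end{proof}

\section{Degrees of subvarieties}\label{sec:deg}

Put $V_w=k^w\binom{2w-1}{w}$. We shall use the identities
\[
\sum_j\binom wj\binom{w-1}{j}=\sum_j\binom wj\binom{w-1}{j-1}=\binom{2w-1}w=\frac12\sum_j\binom wj^2 .
\]

\subsection{Cylinders}
The next proof imitates deletion and restriction for hyperplane arrangements.

\begin{lem}\label{lem:cyl}
An anchored cylinder satisfies $D_1\ge\dfrac{d+1-w}{w+1}\,V_w$.
\end{lem}
\begin{proof}
Let $B^*$ be the class attached to the map $(1/\beta_1:\dots:1/\beta_d)$. For general $t_0$, the fiber $t=t_0$ is a copy of $Y$. A section of $A+kB$ vanishes on it, namely a linear combination of $\alpha_1\beta_1^k$ and $\alpha_2\beta_2^k$. On this fiber $A=kB^*$. Therefore
\[
(A+kB)^{w+1}\ge k^w\sum_j\binom wj\gamma_j(Y),\qquad
\gamma_j(Y)=B^{w-j}(B^*)^j\cdot Y .
\]
The standard Cremona transformation has $\gamma_j(\PP^w)=\binom wj$. By projection to a basis and monotonicity, $\gamma_j\ge\binom wj$ for every $w$-dimensional variety not contained in a coordinate hyperplane.

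Start from a basis and restore the other $d-1-w$ coordinates one at a time. Suppose we pass from the projection $Y''$ on an index set $I$ to the projection $Y'$ on $I\cup\{i\}$. Since $Z$ is anchored, $Y'\cap\{\beta_i=0\}$ has a component of dimension $w-1$ on which no other coordinate vanishes identically. On a model of $Y'$, let $E$ be a prime divisor dominating this component.

Mark with a subscript $I$ the classes that use only the coordinates in $I$. Then $B-B_I$ and $B^*-B^*_I-E$ are effective. For $j\ge1$, monotonicity gives
\[
\gamma_j(Y')\ge B_I^{w-j}(B_I^*)^{j-1}(B_I^*+E)\ge\gamma_j(Y'')+\binom{w-1}{j-1}.
\]
Hence $\gamma_j(Y)\ge\binom wj+(d-1-w)\binom{w-1}{j-1}$ for all $j$. Summing, we obtain $(A+kB)^{w+1}\ge(d+1-w)V_w$.
\end{proof}

\subsection{Covers}
Let $Z$ be a cover with $w\ge1$, and let $I$ be a basis. Let $Z_I\subset\PP^w\times\PP^w$ be the closure of the image of $Z$ under $(\alpha_I,\beta_I)$. Let $\nu$ be the degree of $Z$ over $Z_I$. Consider the bigraded ring
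\[
R_I=\C[\xi,\upsilon,\alpha_i,\beta_i:i\in I]\big/\bigl(\alpha_i\beta_i^k-\xi+\theta_i\upsilon:i\in I\bigr),
\]
in which $\xi$ and $\upsilon$ have bidegree $(1,k)$. Rings of this kind are studied in \cite{HH}; we prove what we need.

\begin{lem}\label{lem:cover}
The ideal of $Z_I$ in $R_I$ is generated by one form. If its bidegree is $(f,g)$, then $f\ge1$ and
\begin{equation}\label{eq:multi}
\delta_j\ge\nu\left(fk^j\binom{w-1}j+gk^{j-1}\binom{w-1}{j-1}\right).
\end{equation}
In particular, $D_1\ge\nu\,(f+g/k)\,V_w\ge V_w$.
\end{lem}
\begin{proof}
As a $\C[\xi,\upsilon]$-module, $R_I$ is spanned by the monomials in $\alpha_I,\beta_I$ that are divisible by no $\alpha_i\beta_i^k$. In $\C[\xi,\upsilon][\beta_I^{\pm1}]$ these become non-zero multiples of distinct Laurent monomials. So $R_I$ is a domain. The same argument, over $\C[\upsilon,\alpha_i]$, shows that $R_I/(\beta_i)$ is a domain, because $\theta_i\ne\theta_j$ for $j\ne i$. Thus the $\beta_i$ are prime elements. Inverting them gives the factorial ring $\C[\xi,\upsilon][\beta_I^{\pm1}]$. By Nagata's criterion, $R_I$ is factorial.

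On eliminating $\xi$ and $\upsilon$, we see that $R_I$ defines a complete intersection of $w-1$ forms of bidegree $(1,k)$ in $\PP^w\times\PP^w$. The subvariety $Z_I$ has codimension one in it, so its ideal is principal. We have $f\ge1$ because $I$ is a basis. The class of $Z_I$ is $(fA+gB)(A+kB)^{w-1}$. Take the coefficient of $A^{w-j}B^j$ and apply monotonicity.
\end{proof}

\subsection{Poles and ramification}
For the rest of \S\ref{sec:deg}, let $k=2$ and $d\ge5$, and let $Z$ be an anchored cover. We use a smooth projective model defined over $\Q$.

An \emph{$i$-divisor} is a prime divisor $E$ of the model such that $\beta(E)$ has dimension $w-1$ and $\beta_i$ is the only coordinate vanishing identically on $\beta(E)$. Since $Z$ is anchored, there are $i$-divisors for every $i$. Call $Z$ \emph{polar} if $\alpha$ maps some $i$-divisor to the $i$th coordinate point. By Galois conjugation, this then happens for every $i$.

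Suppose that $Z$ is not polar, and let $E$ be an $i$-divisor. Then $\ord_E(\alpha_i/\alpha_j)\ge0$ for some $j\ne i$. It follows that $(t-\theta_i)/(t-\theta_j)$ vanishes on $E$, and that
\begin{equation}\label{eq:ram}
\ord_E(t-\theta_i)\ge2\ord_E(\beta_i/\beta_j)\ge2 .
\end{equation}
Consequently
\begin{equation}\label{eq:onE}
(\alpha_j)_{j\ne i}=\bigl((\theta_i-\theta_j)\beta_j^{-2}\bigr)_{j\ne i}
\quad\text{as maps from $E$ to $\PP^{d-2}$.}
\end{equation}

By a \emph{curve section} of $Z$ we mean its intersection with $w-1$ general rational hyperplanes in $\beta$. It is irreducible by Bertini's theorem. It meets every $i$-divisor at general points, and so is anchored. The degrees of $B$ and $A$ on it are $\delta_0$ and $\delta_1$.

\begin{lem}\label{lem:polar}
If $Z$ is polar, then $\alpha_1,\dots,\alpha_d$ are linearly independent on $Z$, and $\delta_1\ge d-1$.
\end{lem}
\begin{proof}
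The image under $\alpha$ of a curve section contains all $d$ coordinate points. So it spans $\PP^{d-1}$, and its degree is at least $d-1$.
\end{proof}

\begin{lem}\label{lem:half}
If $w\le d-2$, then some basis has $\nu(2f+g)\ge3$. Hence $D_1\ge\frac32V_w$.
\end{lem}
\begin{proof}
Otherwise every basis has $\nu=1$ and $(f,g)=(1,0)$. Then the $\alpha_i$ are linearly dependent, and $Z$ is not polar.

Let $j$ be an index lying outside some basis, and let $E$ be a $j$-divisor. Choose $w$ coordinates, other than $\beta_j$, that map $E$ dominantly to $\PP^{w-1}$. Extend them to a basis $I$ not containing $j$. On $Z$ we have a non-trivial relation $\sum_{i\in I}\lambda_i(t-\theta_i)\beta_i^{-2}=0$, and so
\[
t-\theta_j=\frac{\sum_{i\in I}\lambda_i(\theta_i-\theta_j)\beta_i^{-2}}{\sum_{i\in I}\lambda_i\beta_i^{-2}} .
\]
As $\nu=1$, this shows that $\beta_I:Z\to\PP^w$ is birational. It maps $E$ onto a divisor meeting the torus, so $\ord_E$ is the order of vanishing along that divisor. On the torus the numerator has no multiple component, being the pull-back of a linear form under an \'etale map. Hence $\ord_E(t-\theta_j)\le1$, contrary to \eqref{eq:ram}.
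\end{proof}

\subsection{Curves, surfaces and threefolds}
For a curve, write $n=\deg B$ and $m=\deg A$. We first note that any curve as in \S\ref{ss:deg}, anchored or not, satisfies
\begin{equation}\label{eq:kummer}
m=0\ \Longrightarrow\ n\ge2^{d-2}.
\end{equation}
Indeed, if $m=0$, each $(\beta_i/\beta_1)^2$ is a constant multiple of $(t-\theta_i)/(t-\theta_1)$. So $t$ is not constant and has degree at most $2n$. By Kummer theory, its degree is at least $2^{d-1}$.

\begin{lem}\label{lem:curve}
Let $Z$ be an anchored curve with $n\le4$. Then $m\ge d/2-1$ or $m+2n\ge6$. If $d=9$, then $m\ge4$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:polar} we may assume that $Z$ is not polar. By \eqref{eq:ram}, $t$ has degree $\tau\ge2$. By \eqref{eq:kummer}, $m\ge1$. General pencils in $\alpha$ and in $\beta$ map $Z$ birationally into $\PP^1\times\PP^1$, so its genus $\pi$ is at most $(m-1)(n-1)$.

At a point $Q$ of the model, let $v(Q)$ be the vector of the orders of $\beta_1,\dots,\beta_d$, normalized to have minimum $0$. Let $v'(Q)$ be its second largest entry, counting repetitions, and put $s=\sum_Qv'(Q)$. Any two of the sections $\alpha_i\beta_i^2$ span the pencil that defines $t$. Hence $\tau\le m+2n-2s$. By Riemann--Hurwitz, the total ramification of $t$ is
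\begin{equation}\label{eq:RH}
\rho=2\pi-2+2\tau\le2n(m+1)-4s .
\end{equation}
By \eqref{eq:ram}, a zero of $\beta_i$ with $v'=0$ contributes at least its multiplicity to $\rho$.

If $s=0$, then $\rho\ge dn$, and so $m\ge d/2-1$. If $s>0$, some $\beta_i$ has two distinct zeros, and so $n\ge2$. Since $\rho\ge d\ge5$, \eqref{eq:RH} excludes $(n,m)=(2,1)$. Thus $m+2n\ge6$.

Now let $d=9$, and suppose that $m\le3$. Then $s>0$, while $2s\le m+2n-2\le9$. Take $Q$ with $v'(Q)>0$. Let $I(Q)$ be the set of indices at which $v(Q)$ is maximal, so that $1\le\#I(Q)\le8$. As $Q$ runs over its Galois orbit, the sets $I(Q)$ cover all nine indices equally often. So $9$ divides the product of $\#I(Q)$ and the size of the orbit.

As $s\le4$, it follows that the points with $v'>0$ form one orbit of size $3$, with $v'=1$ and $\#I(Q)\in\{3,6\}$. Their vectors $v(Q)$ lie in $\{0,1\}^9$. These vectors are distinct, since $I(Q)$ cannot be Galois invariant. Each $\beta_i$ vanishes at no more than two of the three points.

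Hence $\rho\ge9(n-2)$ and $2\le\tau\le2n-3$, so that $2\pi-2\ge5n-12$. Thus either $n=3$ and $\pi\ge3$, or $n=4$ and $\pi\ge5$. In both cases $\pi>(n-1)(n-2)/2$, so $Z\to Y$ is not birational. Also, $Y$ is not a line: on a line, two coordinates with a common zero are proportional, and $Z$ is anchored.

So $n=4$, and $Z$ is a double cover of a conic. None of the three points is a ramification point of this cover, since $v$ is even at such a point. Each therefore shares its vector $v$ with a second point, which must be another of the three. This contradicts their distinctness.
\end{proof}

\begin{lem}\label{lem:linear}
Let $d=9$ and $w\ge2$. If $\delta_0=1$, then $\delta_1\ge6$.
\end{lem}
\begin{proof}
We may assume that $Z$ is not polar. The variety $Y$ is a linear space. The coordinate hyperplanes cut a general plane in $Y$ in nine distinct lines, not all concurrent.

Suppose that each line met the others in at most three points. A point lying on four lines would give four intersection points on any line missing it. So each point would lie on at most three lines, and there would be at most $1+3\cdot2=7$ lines. Hence some line, say $\beta_1=0$, meets the others in $r\ge4$ points.

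On a general line in $Y\cap\{\beta_1=0\}$, the map \eqref{eq:onE} therefore has degree at least $2(r-1)\ge6$. If $E$ is a $1$-divisor, we get $\delta_1\ge A\,B^{w-2}E\ge6$.
\end{proof}

\begin{lem}\label{lem:nine}
Let $d=9$. Then $D_1\ge28$ if $w=2$, and $D_1\ge128$ if $w=3$.
\end{lem}
\begin{proof}
Take a basis as in Lemma~\ref{lem:half}.

Let $w=3$, so that $D_1=8\delta_0+12\delta_1+6\delta_2+\delta_3$. If $\nu(2f+g)\ge4$, then $D_1\ge2V_3=160$. Otherwise $\nu=f=g=1$, and \eqref{eq:multi} gives
\[
\delta_0\ge1,\qquad\delta_1\ge5,\qquad\delta_2\ge8,\qquad\delta_3\ge4 .
\]
These values give $120$. By Lemma~\ref{lem:linear}, one of the first two inequalities is strict, and so $D_1\ge128$.

Let $w=2$, so that $D_1=4\delta_0+4\delta_1+\delta_2$. By \eqref{eq:multi}, $\delta_1\ge3$. If $\delta_0\le4$, then $\delta_1\ge4$, by Lemma~\ref{lem:curve} applied to a curve section. If $\delta_0=1$, then $\delta_1\ge6$. So $\delta_0+\delta_1\ge7$ unless $(\delta_0,\delta_1)=(2,4)$.

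In that last case $Z$ is not polar. Cut it by a general rational hyperplane in $\alpha$. The section has $B$-degree $4$ and $A$-degree $\delta_2$. Applying \eqref{eq:kummer} to a component, we see that $\delta_2>0$. So the section is irreducible, by Bertini's theorem. By \eqref{eq:onE}, $\alpha$ is non-constant on each $i$-divisor. The section therefore meets each $i$-divisor at general points, and so is anchored. Lemma~\ref{lem:curve} gives $\delta_2\ge4$, and again $D_1\ge28$.
\end{proof}

\section{Power-free values and root numbers}\label{sec:proofs}

\subsection{Large primes}
We begin with the bound in Theorem~\ref{thm:k}. Take $c=1$ and $u=1$. By Lemmas~\ref{lem:cyl} and~\ref{lem:cover}, every anchored variety has
\[
D_1\ge\frac{2V_w}{w+1}=k^wC_w .
\]
So \eqref{eq:hyp} holds with $\sigma_w=k^{-1}(1+1/w)C_w^{-1/w}$. These numbers decrease, because the Catalan numbers are log-convex and $C_0=1$. Proposition~\ref{prop:count} gives $T_k(N)\ll N^{\Theta_d/k+\epsilon}$.

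For the bound in Theorem~\ref{thm:sq}, take $k=2$ and $c=c_d$. The primes $p\le N^{c_d}$ contribute $O(N^{c_d})$ pairs, so it remains to bound $\#\cS$. The values of $V_1,\dots,V_8$ are
\[
2,\quad12,\quad80,\quad560,\quad4032,\quad29568,\quad219648,\quad1647360 .
\]
Lemmas~\ref{lem:cyl}, \ref{lem:cover}, \ref{lem:half} and~\ref{lem:nine} give the following lower bounds for $D_1$, valid for anchored varieties of both kinds.
\[
\begin{array}{c|rrrrrrr}
d\backslash w&2&3&4&5&6&7&8\\\hline
5&16&60&224\\
6&18&80&336&1344\\
7&18&100&448&2016&8448\\
8&18&120&560&2688&12672&54912\\
9&28&128&672&3360&16896&82368&366080
\end{array}
\]
Hence \eqref{eq:hyp} holds for $w\ge2$, with $u=1$ and the following values of $\sigma_w$.
{\small
\[
\begin{array}{c|llllllll|l}
d\backslash w&1&2&3&4&5&6&7&8&\text{sum}\\\hline
5&.4200&.3750&.3406&.3232&&&&&1.4588\\
6&.4404&.3536&.3095&.2920&.2842&&&&1.6797\\
7&.3536&.3536&.2873&.2718&.2620&.2586&&&1.7869\\
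8&.3536&.3536&.2704&.2570&.2474&.2417&.2404&&1.9641\\
9&.28348&.28348&.26457&.24551&.23655&.23032&.22686&.22684&1.99761
\end{array}
\]}

We must still check $w=1$. A cylinder has $D_1\ge d$, and $2/d\le\sigma_1$. For a curve, the left side of \eqref{eq:hyp} is
\[
\frac{2\,(1+(u-1)a)}{um+2n},\qquad a=1-\frac{2c_d}d .
\]
The choice $u=1$ suffices if $d\le8$ and $m+2n\ge6$, or if $d=9$ and $n\ge5$. In all other cases Lemma~\ref{lem:curve} gives $m\ge m_0=\lceil d/2\rceil-1$. The expression is then at most $2a/m_0+2/u$. For $d=5,\dots,9$, the number $2a/m_0$ is at most
\[
0.416,\quad0.44,\quad0.326,\quad0.339,\quad0.278
\]
respectively. Each of these is less than $\sigma_1$, so a large fixed $u_0$ suffices.

In each row the sum is less than $c_d$. Proposition~\ref{prop:count} now gives $T_2(N)\ll N^{c_d}$.

\subsection{Densities}
Let $P$ be a form without repeated factors. At a coprime pair, a large prime divides at most one irreducible factor of $P$. So $T_k(N)$ is at most the sum of the corresponding counts for the factors. Linear factors contribute $O(1)$. For $k=2$, factors of degree $2$, $3$ or $4$ are covered by the bound in Theorem~\ref{thm:k}, since $\Theta_4<4$. Under the hypotheses of either theorem we thus have $T_k(N)\ll N^{\vartheta}$ for some $\vartheta\in(1,2)$. In particular, $\mathfrak A_2(P)$ holds for $\deg_{\irr}P\le9$.

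Fix a large $p_0$. We count the pairs in $[-N,N]^2$ with $p^k\mid P(x,y)$ for some $p>p_0$.
\begin{itemize}
\item Those with $p\mid\gcd(x,y)$ number $O(N^2/p_0)$.
\item Suppose $p\le N$ and $p\nmid\gcd(x,y)$. A variable prime to $p$ confines the other to $O(1)$ classes modulo $p^2$. These pairs number
\[
\ll\sum_{p_0<p\le N}N\Bigl(\frac N{p^2}+1\Bigr)\ll\frac{N^2}{p_0}+\frac{N^2}{\log N}.
\]
\item For $p>N$, divide by $g=\gcd(x,y)$. The non-zero pairs of this kind number at most $\sum_{g\le N}T_k(N/g)\ll N^\vartheta$.
\end{itemize}
Apply the Chinese remainder theorem to the primes up to $p_0$. Then let $N\to\infty$, and finally let $p_0\to\infty$. This gives the stated densities for forms.

In one variable, the primes $p_0<p\le N$ remove $O(N/p_0+N/\log N)$ of the arguments up to $N$. The larger primes remove at most $T_k(N)$ of them, where $T_k$ refers to the homogenized polynomial. This is $o(N)$ when $k>\Theta_d$. Theorems~\ref{thm:sq} and~\ref{thm:k} are proved.\qed

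\subsection{Root numbers}
If $\deg_{\irr}B'_\cE\le9$, then $\mathfrak A_2(B'_\cE)$ holds by Theorem~\ref{thm:sq}. Theorem~\ref{thm:root} now follows from (H) and the cases of $\mathfrak B_2$ listed in the introduction.\qed

\medskip
For an example, take the family with invariants
\[
c_4(t)=t^2(t^9+2)(t^9-1726),\qquad c_6(t)=t^3(t^9+2)(t^9-1726)^2 .
\]
Its discriminant is $t^6(t^9+2)^2(t^9-1726)^3$. The only multiplicative place is at infinity, so $M_\cE$ is linear. Both factors of degree $9$ are Eisenstein at $2$, and both give factors of $B'_\cE$. The family is therefore outside the unconditional range of \cite{He1}. By Theorem~\ref{thm:root}, its root numbers average to zero over the rationals.

\section{Final remarks}\label{sec:final}
One would like Theorem~\ref{thm:root} with no hypothesis beyond the non-constancy of $M_\cE$. We fall short of this in two ways. We prove no new case of Chowla's conjecture, which by (H) cannot be bypassed. We also leave $\mathfrak A_2$ open in degree $10$ and higher, and we prove no new square-free case in one variable.

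The present argument has little room left for squares. For $k=2$ and $Z=\Aff^d$ one has exactly $D_1=2^{d-1}C_{d-1}$. With $u=1$, the first cut alone therefore costs the exponent $\frac d2\,C_{d-1}^{-1/(d-1)}$. This is $1.946\ldots$ for $d=10$ and exceeds $2$ for $d\ge11$. Degree $10$ would thus require considerably sharper bounds in \S\ref{sec:deg}, and degree $11$ a different first step.

\end{document}
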